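\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\FFF}{\mathbf{F}}
\newcommand{\KKK}{\mathbf{K}}
\newcommand{\EEE}{\mathbf{E}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Om}{\boldsymbol{\Omega}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
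\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\dl}{\operatorname{dl}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Op}{\mathrm{O}_p}
\newcommand{\Ru}{\mathrm{R}_u}
\def \ge {\geqslant}
\def \le {\leqslant}

\title[A sharp Jordan bound for Cremona groups]{A sharp Jordan bound for Cremona groups of arbitrary rank over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be a power of a prime $p$. For every $n\ge 2$ and all but finitely many~$q$, we prove that each finite subgroup of the Cremona group $\Cr_n(\FFF_q)$ has a normal $p$-subgroup of derived length at most $n-1$ and index at most $|\PGL_{n+1}(\FFF_q)|$. Both bounds are sharp, and the extremal subgroup is unique up to conjugation. For the remaining $q$ the index is bounded in terms of~$n$.
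\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{Cremona group} $\Cr_n(\kk)$ of rank $n$ consists of the birational transformations of $\PP^n$ over a field~$\kk$. A list of its finite subgroups is out of reach for large $n$, so one looks for structural restrictions on them. The basic restriction is modelled on Jordan's theorem about linear groups.

\begin{definition}[{\cite[Definition~2.1]{Popov}}]
A group is \emph{Jordan} if, for some number $J$, all its finite subgroups have normal abelian subgroups of index at most~$J$.
\end{definition}

In characteristic zero the Cremona groups are Jordan. This is due to J.-P.\,Serre~\cite{Serre} in rank~$2$. In arbitrary rank it is due to Yu.\,Prokhorov and C.\,Shramov~\cite{PS16}, whose proof relies on the boundedness of Fano varieties established by C.\,Birkar~\cite{Birkar}. In characteristic $p>0$, a weaker property of $\Cr_2(\kk)$ was proved by Y.\,Chen and Shramov~\cite{CS}. Over the field $\FFF_q$, where $q$ is a power of~$p$, there is the following precise result.

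\begin{theorem}[{\cite[Theorem~1.2]{PS}, \cite{Vikulova}}]\label{theorem:plane}
Every finite subgroup of $\Cr_2(\FFF_q)$ has a normal abelian subgroup of index at most $|\PGL_3(\FFF_q)|$ if $q\neq 2$, and at most $720$ if $q=2$. These bounds are attained.
\end{theorem}

Prokhorov and Shramov proved this for $q\notin\{2,4,8\}$, and A.\,Vikulova found the constants for the three remaining fields. Recently A.\,Zaitsev~\cite{Zaitsev} showed that the birational automorphism group of every geometrically irreducible surface over $\FFF_q$ is Jordan, while $\Cr_n(\FFF_q)$ is not Jordan for $n\ge 3$. Thus in higher rank abelian groups must be replaced by a wider class. Our purpose is to identify this class and to find the optimal constant.

\begin{theorem}\label{theorem:main}
For every $n\ge 2$ there are constants $q_0(n)$ and $J(n)$ with the following property. Every finite subgroup $G\subset\Cr_n(\FFF_q)$ contains a normal $p$-subgroup of derived length at most $n-1$ whose index is at most
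$$
|\PGL_{n+1}(\FFF_q)|=q^{n(n+1)/2}\prod_{i=2}^{n+1}(q^i-1)
$$
if $q\ge q_0(n)$, and at most $J(n)$ if $q<q_0(n)$. For $q\ge q_0(n)$, the smallest index of such a subgroup equals $|\PGL_{n+1}(\FFF_q)|$ if and only if $G$ is conjugate to $\Aut(\PP^n)$.
\end{theorem}

There is no restriction on the characteristic: the threshold concerns only the number of elements of the field. The derived length cannot be lowered for any $n$ and $q$, whatever bound on the index one allows (Example~\ref{example:triangular}). We deduce Theorem~\ref{theorem:main} from the following dichotomy, which holds for all~$q$ and for a wider class of varieties.

\begin{theorem}\label{theorem:gap}
For every $n\ge 1$ there is a constant $C(n)$ with the following property. Let $X$ be a separably rationally connected variety of dimension $n$ over $\FFF_q$, and let $G\subset\Bir(X)$ be a finite subgroup. Then either some birational map $X\dashrightarrow\PP^n$ conjugates $G$ into $\PGL_{n+1}(\FFF_q)$, or $G$ contains a normal $p$-subgroup of derived length at most $n-1$ and index at most $C(n)q^{n^2+2}$.
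\end{theorem}

The exponent $n^2+2$ is optimal for $n\ge 2$ (Example~\ref{example:product}). The same method applies to infinite fields such as $\FFF_q(t)$ and $\FFF_q((t))$.

\begin{theorem}\label{theorem:fields}
The constants $q_0(n)$ and $J(n)$ can be chosen so that the following holds for every field $\kk\supset\FFF_q$ in which $\FFF_q$ is algebraically closed. Every finite subgroup of $\Cr_n(\kk)$ contains a normal $p$-subgroup of derived length at most $n$ whose index is at most $|\PGL_{n+1}(\FFF_q)|$ if $q\ge q_0(n)$, and at most $J(n)$ otherwise.
\end{theorem}

Over any other field of characteristic $p$ no such bound exists, since then already $\PGL_2(\kk)$ has arbitrarily large finite non-abelian simple subgroups.

We do not obtain an explicit value of $q_0(n)$, and we do not find the optimal constants for $q<q_0(n)$. Some exceptions are unavoidable: besides $(n,q)=(2,2)$, the bound $|\PGL_{n+1}(\FFF_q)|$ fails for $(n,q)=(3,2)$, see Example~\ref{example:S8}. We do not know whether there are other exceptional pairs.

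\medskip
Here is an outline of the argument. In~\cite{PS} a finite group is made to act on a del Pezzo surface or a conic bundle, and its action on the generic fiber is controlled because the field $\FFF_q(t)$ has few roots of unity. We follow this scheme. However, resolution of singularities, the Minimal Model Program, and boundedness of Fano varieties are not available in our generality (see~\cite{Jiang} and the references there for threefolds in large characteristic). Instead, we take an invariant divisor that has the least degree on a very free curve among those with a large Seshadri constant. From it we construct an equivariant fibration whose reduced fibers have bounded degree. If this fibration is inseparable, we use Wronskians to change the divisor so that the fibers become smaller. The outcome is an equivariant tower of separable fibrations with fibers of bounded degree. A step of relative dimension $d$ contributes at most a constant times $q^{d^2+2d}$ to the index, so only a tower with a single step can compete with~$\PP^n$.

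Several tools are borrowed from the study of local positivity. The use of the Cartier operator to separate jets is due to M.\,Musta\c{t}\u{a} and K.\,Schwede~\cite{MS}, see also~\cite{Murayama}. Differentiation of sections at a general point, and the fibrations it produces, go back in characteristic zero to~\cite{EKL} and~\cite{HK}. The numbers $a_i$ in Section~\ref{section:fibrations} are variants of the successive minima of~\cite{AI} and~\cite{FL}. The positivity that we extract from inseparability is related to the one found in~\cite{JW}.

Section~\ref{section:groups} contains the group theory that we need, and Section~\ref{section:examples} shows that our bounds are sharp. In Section~\ref{section:jets} we choose the divisor. The fibration is constructed in Section~\ref{section:fibrations}, and the inseparable case is treated in Section~\ref{section:inseparable}. The three theorems are proved in Section~\ref{section:towers}.

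Varieties are geometrically integral, and all fields have characteristic $p>0$. A rational curve in a smooth variety is \emph{very free} if the pull-back of the tangent bundle to $\PP^1$ is ample. We call a variety over a perfect field $\kk$, and also its function field, \emph{separably rationally connected} if it has a normal projective birational model whose smooth locus contains a very free curve over~$\bar{\kk}$. The derived length of a group $G$ is denoted by $\dl(G)$, and the largest normal $p$-subgroup of a finite group $G$ by $\Op(G)$.

\section{Groups}\label{section:groups}

This section is devoted to linear algebraic groups and their finite subgroups. Algebraic groups are reduced, possibly disconnected, and are identified with their points over an algebraically closed field. Kernels, stabilizers, and faithfulness refer to points. For such a group $A$, with identity component $A^0$ and unipotent radical $\Ru(A)$, set
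$$
\rd(A)=\dim A-\dim\Ru(A).
$$
This number is additive in short exact sequences, and vanishes if $A$ contains no non-trivial torus.

\begin{lemma}\label{lemma:dimension}
Let $A$ act faithfully on a variety $F$ of dimension $d\ge 1$.
\begin{enumerate}
\item If $\Ru(A)$ has an open orbit, then $\rd(A)\le d^2$.
\item Either $\rd(A)\le d^2+2$, or $F\cong\PP^d$ and $\rd(A)=d^2+2d$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $A$ is connected. In~(1), the stabilizer $S$ of a point $x$ of the open orbit surjects onto $A/\Ru(A)$. The kernel of $S\to\GL(T_xF)$ contains no non-trivial torus, so $\rd(A)\le\rd(S)\le d^2$.

We prove~(2) by induction on $d$. First let $N\subset A$ be a subgroup whose general orbits have dimension $e<d$. A maximal torus of $N$ has finite stabilizer at a general point. The kernel of the action of $N$ on the orbit of this point is normal in $N$, hence contains no non-trivial torus. By induction,
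\begin{equation}\label{eq:orbit}
\rd(N)\le e^2+2e.
\end{equation}
So we may assume that $A$ has an open orbit $O$, with stabilizer~$S$. Suppose that a non-trivial connected normal subgroup $N$ has orbits of dimension $e<d$ on $O$. Then $e>0$, and the kernel of the action of $A$ on the $(d-e)$-dimensional variety $A/NS$ also has orbits of dimension $e$ on $O$. By~\eqref{eq:orbit} and induction,
$$
\rd(A)\le e^2+2e+(d-e)^2+2(d-e)\le d^2+2.
$$

Thus we may assume that all non-trivial connected normal subgroups are transitive on $O$, and by~(1) that $A$ is reductive. A subgroup commuting with a transitive one acts freely on $O$. Hence $\dim A\le 2d\le d^2+2$, unless $A$ is almost simple.

Let $A$ be almost simple. Realize $A/S$ as an orbit that spans the projectivization of a representation. The limit of a general point of this orbit under a general dominant one-parameter subgroup is a highest weight line of non-zero weight. Its stabilizer $P$ is a proper parabolic subgroup, and $d\ge\dim A/P$, with equality only if $S$ is conjugate to $P$. For the types
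$$
\mathrm{A}_l,\quad \mathrm{B}_l\ \text{and}\ \mathrm{C}_l\ (l\ge 2),\quad \mathrm{D}_l\ (l\ge 4),\quad \mathrm{G}_2,\quad \mathrm{F}_4,\quad \mathrm{E}_6,\quad \mathrm{E}_7,\quad \mathrm{E}_8
$$
the least values of $\dim A/P$ are $l$, $2l-1$, $2l-2$, $5$, $15$, $16$, $27$, $57$. This gives $\dim A\le d^2+2$, unless $A$ has type $\mathrm{A}_d$ and $S$ is parabolic. In that case $F=O$ is smooth and complete, and a maximal torus acts on it with a dense orbit and $d+1$ fixed points. A toric variety with these properties is~$\PP^d$.
\end{proof}

\begin{lemma}\label{lemma:unipotent}
If a unipotent group $U$ acts transitively on a variety of dimension $e$, then the $e$-th derived subgroup of $U$ acts trivially.
\end{lemma}

\begin{proof}
We may assume that the action is faithful and $e>0$. Since $U$ is nilpotent of positive dimension, the identity component $Z$ of its center is non-trivial. If $S$ is the stabilizer of a point, then $U/ZS$ is irreducible of dimension less than~$e$. An element acting trivially on $U/ZS$ preserves each $Z$-orbit, and acts on it as an element of $Z$. Such elements commute with each other, and we conclude by induction.
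\end{proof}

\begin{corollary}\label{corollary:length}
Let $A$ act faithfully on a variety of dimension $d\ge 1$, and let $P\subset A$ be a finite $p$-subgroup whose image in $A/A^0$ is abelian. Then $\dl(P)\le d$.
\end{corollary}

\begin{proof}
By the Borel--Tits theorem \cite[\S\S30.3--30.4]{Humphreys}, a unipotent subgroup of a connected reductive group lies in the unipotent radical of a parabolic subgroup canonically attached to it. Applying this in $A^0/\Ru(A)$, we find a connected unipotent group $U\supset P\cap A^0$ normalized by~$P$. If $U$ has an open orbit, apply Lemma~\ref{lemma:unipotent} to the action of $UP$ on it. Otherwise the same lemma gives $\dl(U)\le d-1$, while $UP/U$ is abelian.
\end{proof}

\begin{corollary}\label{corollary:bottom}
Let $A$ act faithfully on a variety $F$ of dimension $d\ge 1$, everything being defined over $\FFF_q$. Then $A$ has a normal unipotent subgroup $U'$, defined over $\FFF_q$, such that $\dl(U')\le d-1$ and
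$$
\dim A/U'\le\max\{\rd(A),\,d^2+1\}.
$$
\end{corollary}

\begin{proof}
Put $U=\Ru(A)$. If $\dl(U)\le d-1$, take $U'=U$. Otherwise, by Lemma~\ref{lemma:unipotent}, the group $U$ has an open orbit $O$, and the orbits of $[U,U]$ on $O$ have dimension at least $d-1$. Let $S\subset U$ be the stabilizer of a point of $O$. The subgroup $[U,U]S$ does not depend on the point, so it is normal in $A$ and is defined over $\FFF_q$. It differs from $U$ because $U$ is nilpotent, and thus has codimension~$1$ in $U$. Let $U'$ be its identity component. The orbits of $U'$ on $O$ have dimension $d-1$, so $\dl(U')\le d-1$. Finally, $\dim A/U'\le d^2+1$ by Lemma~\ref{lemma:dimension}(1).
\end{proof}

Recall that a semisimple representation of a finite group over an algebraically closed field is determined by its characteristic polynomials (the Brauer--Nesbitt theorem). It can be realized over any finite field that contains their coefficients \cite[Lemme~6.13]{DS}. Also, the semisimplification of a faithful representation of $\Gamma$ has kernel $\Op(\Gamma)$. By the \emph{total degree} of a subset of an affine space we mean the sum of the degrees of the irreducible components of its closure.

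\begin{lemma}\label{lemma:count}
Let $\EEE\supset\FFF_q$ be a field in which $\FFF_q$ is algebraically closed.
\begin{enumerate}
\item If $A\subset\GL_N(\bar{\EEE})$ is an algebraic group of total degree $b$, and $\Gamma$ is a finite subgroup of $A\cap\GL_N(\EEE)$, then $[\Gamma:\Op(\Gamma)]\le bq^{\rd(A)}$.
\item If $\Gamma\subset\PGL_N(\EEE)$ is finite, then $[\Gamma:\Op(\Gamma)]\le|\PGL_N(\FFF_q)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a basis of $\bar{\EEE}^N$ adapted to a composition series for $\Gamma$ that refines one for $A$. Let $\pi$ be the linear projection onto the matrices that are block diagonal for the finer series. The map $\pi|_A$ factors through $A/\Ru(A)$, so $\pi(A)$ has dimension at most $\rd(A)$ and total degree at most~$b$. The map $\pi|_\Gamma$ is the semisimplification. Its characteristic polynomials have coefficients in $\EEE\cap\bar{\FFF}_q=\FFF_q$, so after a conjugation $\pi(\Gamma)\subset\GL_N(\FFF_q)$. Finally, a set of dimension $m$ and total degree $b$ has at most $bq^m$ points with coordinates in $\FFF_q$, as one sees by slicing it with the level sets of the coordinates and using B\'ezout's theorem.

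(2) Let $\tilde\Gamma\subset\SL_N(\bar{\EEE})$ be the preimage of $\Gamma$, and let $\rho$ be its semisimplification, realized over $\bar{\FFF}_q$. Extend the Frobenius automorphism of $\bar{\FFF}_q/\FFF_q$ to $\sigma\in\Aut(\bar{\EEE}/\EEE)$. Then $\sigma(g)=\chi(g)g$ for a character $\chi$ of $\tilde\Gamma$, so $\sigma\circ\rho\cong\chi\rho$. By Lang's theorem we can conjugate $\rho$ so that $\sigma\circ\rho=\chi\rho$. Now $\rho$ induces a homomorphism $\Gamma\to\PGL_N(\FFF_q)$ whose kernel consists of unipotent elements.
\end{proof}

We will use the theorem of Larsen and Pink \cite[Theorem~0.2]{LP}. It provides a constant $J_N$, depending only on $N$, such that every finite subgroup $\Lambda\subset\GL_N(\bar{\FFF}_p)$ has normal subgroups $\Lambda_1\supset\Lambda_2\supset\Lambda_3$ with the following properties: $[\Lambda:\Lambda_1]\le J_N$, the group $\Lambda_1/\Lambda_2$ is a product of non-abelian simple groups, $\Lambda_2/\Lambda_3$ is abelian of order coprime to $p$, and $\Lambda_3$ is a $p$-group.

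\begin{lemma}\label{lemma:extension}
Let $\Gamma$ be a normal subgroup of a finite group $G$ such that $G/\Gamma$ is a $p$-group. Suppose that $\Gamma$ has a faithful $N$-dimensional representation in which elements conjugate in $G$ have equal characteristic polynomials. Then
$$
[G:\Op(G)]\le J_N\,[\Gamma:\Op(\Gamma)].
$$
\end{lemma}

\begin{proof}
Dividing by $\Op(\Gamma)$ and passing to the semisimplification, we may assume that $\Op(\Gamma)$ is trivial and that $\Gamma\subset\GL_N(\bar{\FFF}_p)$ acts semisimply. Each element of $G$ acts on $\Gamma$ as conjugation by some matrix. Choose one matrix for each element, and let $\Lambda$ be the finite group generated by these matrices and $\Gamma$. The groups $\Lambda$ and $G$ have the same image $\bar G$ in $\operatorname{Out}(\Gamma)$, and it is a $p$-group. The normal subgroup $\Lambda_3$ meets $\Gamma$ trivially and hence commutes with it. Since $\Lambda_1/\Lambda_3$ has no non-trivial $p$-quotients, we get $|\bar G|\le J_N$.

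The center $Z$ of $\Gamma$ has order coprime to $p$. The centralizer of $\Gamma$ in $G$ is a central extension of a $p$-group by $Z$, so it equals $Z\times P$ with $P\subset\Op(G)$. It remains to note that $|G|=|\bar G|\cdot|\Gamma|\cdot|P|$.
\end{proof}

\section{Examples}\label{section:examples}

The examples in this section show the limits of what can be proved. We assume that $n\ge 2$.

\begin{example}\label{example:Pn}
The group $\Aut(\PP^n)=\PGL_{n+1}(\FFF_q)$ has a non-abelian simple normal subgroup with trivial centralizer. Thus it has no non-trivial solvable normal subgroups. Its order is greater than $\frac12q^{n^2+2n}$.
\end{example}

\begin{example}\label{example:product}
Let $q>9$. The group $\PGL_n(\FFF_q)\times\PGL_2(\FFF_q)$ acts on $\PP^{n-1}\times\PP^1$. Its order is greater than $\frac14q^{n^2+2}$, and it has no non-trivial solvable normal subgroups. It does not embed into $\PGL_{n+1}(\FFF_q)$. Indeed, otherwise the universal central extension $\SL_n(\FFF_q)\times\SL_2(\FFF_q)$ of its commutator subgroup would have a representation of dimension $n+1$ that is non-trivial on both factors. Looking at composition factors, we see that such a representation has dimension at least $\min\{2n,n+2\}$.
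\end{example}

\begin{example}\label{example:triangular}
Give the variable $y_i$ the weight $p^i$, and let $U$ be the connected unipotent group of transformations
$$
y_i\mapsto y_i+P_i(y_1,\ldots,y_{i-1}),\qquad 1\le i\le n-1,
$$
where $P_i$ has weighted degree at most $p^i$. The group $U(\FFF_p)$ acts on $\FFF_p^{n-1}$ through the iterated wreath product of $n-1$ copies of $\ZZ/p\ZZ$, so $\dl(U)\ge n-1$. The group $U(\FFF_q(t))$ is a locally finite subgroup of $\Cr_n(\FFF_q)$. Suppose that all its finite subgroups have subgroups of bounded index and derived length at most $n-2$. By compactness, $U(\FFF_q(t))$ itself has such a subgroup. This is impossible, because a subgroup of finite index is Zariski dense in~$U$.
\end{example}

\begin{example}\label{example:S8}
Let $X\subset\PP^5$ be given over $\FFF_2$ by the equations
$$
\sum_{i=1}^3u_iv_i=\sum_{i=1}^3(u_i^2v_i+u_iv_i^2)=0.
$$
The cubic is the polar form of the quadric evaluated on a point and its Frobenius image. Hence $X$ is invariant under $\mathrm{O}_6^+(\FFF_2)\cong\mathfrak{S}_8$. Away from two planes, the quadric is fibered into the lines $(\lambda u:\mu v)$ over the flag threefold $\{\sum u_iv_i=0\}\subset\PP^2\times\PP^2$. On such a line the cubic equals
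$$
\lambda\mu\Big(\lambda\sum u_i^2v_i+\mu\sum u_iv_i^2\Big).
$$
The first sum vanishes on the irreducible surface of flags whose line contains the Frobenius image of their point, and the second sum does not vanish identically there. So $X$ is irreducible and birational to the flag threefold. Therefore $\Cr_3(\FFF_2)$ contains $\mathfrak{S}_8$. This group has order $2|\PGL_4(\FFF_2)|$ and no non-trivial solvable normal subgroups.
\end{example}

\section{Divisors and jets}\label{section:jets}

In this section we attach a supply of divisors to a finite group of birational transformations. Until the end of Section~\ref{section:inseparable}, the ground field $\kk$ is an arbitrary perfect field. Recall that a general deformation of a very free curve is not contained in a given divisor and misses a given closed subset of codimension at least~$2$, see \cite[\S II.3]{Kollar}.

\begin{lemma}\label{lemma:model}
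Let $\KKK$ be a separably rationally connected function field, let $\kk\subsetneq\EEE\subset\KKK$ be a subfield such that $\KKK/\EEE$ is separable, and let $G\subset\Aut(\EEE/\kk)$ be a finite group. Then $\EEE$ has a normal projective model with a regular action of $G$ whose smooth locus contains a very free curve.
\end{lemma}

\begin{proof}
Let $X$ be a normal projective model of $\KKK$ with a very free curve in its smooth locus, and let $Y_0$ be a projective model of $\EEE$. Only finitely many prime divisors of $X$ have images of codimension at least $2$ in $Y_0$. Their valuations restrict to divisorial valuations of $\EEE$, so after replacing $Y_0$ by a higher model there are no such divisors. Let $Y$ be the normalized closure of the image of the map $Y_0\dashrightarrow Y_0^{|G|}$ whose components are the elements of $G$. Outside a subset of codimension at least~$2$, the map $X\dashrightarrow Y$ is a generically smooth morphism to the smooth locus of $Y$. It sends a general very free curve to a very free curve.
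\end{proof}

Fix a normal projective variety $X$ of dimension $n\ge 1$, a finite group $G\subset\Aut(X)$, and a very free curve in the smooth locus of $X$. Put $\KKK=\kk(X)$. A \emph{divisor} is an integral Weil divisor, and $H^0(D)$ is regarded as a subspace of~$\KKK$. For $\QQ$-divisors we write $D\preceq D'$ if $D'-D$ is $\QQ$-linearly equivalent to an effective $\QQ$-divisor. Let $\deg D$ be the degree of $D$ on the very free curve. It is an integer for a divisor, and is non-negative if $D\succeq 0$. It is negative for the first Chern class of any non-zero subsheaf of a Frobenius pull-back of $\Omega^1_X$; in particular, $\deg K_X<0$. By Hilbert's Theorem~90, the first Chern class of a $G$-equivariant sheaf is represented by a $G$-invariant divisor. We choose $K_X$ to be $G$-invariant.

Let $\Om$ be an algebraically closed field of countably infinite transcendence degree over $\kk$. A point $x\in X(\Om)$ is \emph{generic} if it lies over the generic point of~$X$. The group $\Aut(\Om/\kk)$ is transitive on generic points. For a subfield $\EEE\subset\KKK$, let $\EEE_x\subset\Om$ be the field of values of its elements at $x$. Let $(\cO_x,\fm_x)$ be the local ring of $X_{\Om}$ at $x$. Non-zero elements of $\KKK$ are units in $\cO_x$, and a $\kk$-subspace $W\subset\KKK$ gives a subspace $W_{\Om}=W\otimes\Om$ of $\cO_x$.

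We say that $W$ \emph{separates $j$-jets} if $W_{\Om}$ surjects onto $\cO_x/\fm_x^{j+1}$. Given local coordinates $\xi_1,\ldots,\xi_n$ at $x$, order the monomials by degree and then lexicographically. For $0\neq s\in\cO_x$, let $\nu(s)\in\ZZ_{\ge 0}^n$ be the exponent of the smallest monomial in the expansion of $s$. Then $W$ separates $j$-jets if and only if $\nu$ takes on $W_{\Om}$ all values $\alpha$ with $|\alpha|\le j$. In particular, the orders of separated jets add up when subspaces are multiplied. Therefore the Seshadri constant
$$
\varepsilon(L)=\sup\{j/m\mid H^0(mL)\ \text{separates $j$-jets}\}
$$
is homogeneous and monotone with respect to $\preceq$ on divisors $L\succeq 0$. It is positive exactly when $L$ is big. Write $\mathbf{1}=(1,\ldots,1)$.

\begin{lemma}\label{lemma:adjoint}
Let $L$ be a divisor.
\begin{enumerate}
\item If $\varepsilon(L)>2n+2$, then $L+2K_X\succeq 0$.
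\item If $Q$ is a power of $p$ and $\nu$ takes the value $Q\beta+(Q-1)\mathbf{1}$ on $H^0(K_X+QL)_{\Om}$, then it takes the value $\beta$ on $H^0(K_X+L)_{\Om}$.
\item If $\varepsilon(L)>n+1$, then $H^0(K_X+L)$ separates $1$-jets.
\end{enumerate}
\end{lemma}

\begin{proof}
We work on the smooth locus of $X$. If $H^0(mL)$ separates $j$-jets, then the bundle of $j$-jets of $mL$ is generically generated by global sections. Its determinant is a positive multiple of $mL+\frac{j}{n+1}K_X$. This proves~(1).

The iterated Cartier operator maps $H^0(K_X+QL)_{\Om}$ to $H^0(K_X+L)_{\Om}$. In coordinates it is
$$
\sum c_\alpha\xi^\alpha\,d\xi\mapsto\sum c_{Q\beta+(Q-1)\mathbf{1}}^{1/Q}\,\xi^\beta\,d\xi,
$$
which gives~(2). In~(3) the divisor $L$ is big, so $H^0(K_X+bL)\neq 0$ for all large~$b$. Hence $H^0(K_X+QL)$ separates $(n+1)Q$-jets for large $Q$, and~(2) applies to all $\beta$ with $|\beta|\le 1$.
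\end{proof}

Among the $G$-invariant big divisors with Seshadri constant greater than $2n+2$, choose a divisor $L_0$ of the least degree. Put $L_1=L_0+K_X$. By Lemma~\ref{lemma:adjoint}(1),
\begin{equation}\label{eq:L1}
L_0\preceq 2L_1,\qquad -L_1\preceq K_X\preceq L_1.
\end{equation}
By Lemma~\ref{lemma:adjoint}(3), we can fix an effective divisor $H_1\sim L_1$ and a separating transcendence basis $t_1,\ldots,t_n\in H^0(H_1)$ of $\KKK$. From now on $\xi_i=t_i-t_i(x)$. Let $\partial^\alpha$ be the Hasse derivatives with respect to the $t_i$, so that the expansion of $h\in\KKK$ at $x$ is $\sum\partial^\alpha h(x)\xi^\alpha$.

\begin{definition}
Let $c$ be a positive integer. A $G$-invariant divisor $L$ is \emph{$c$-small} if $\deg L<\deg L_0$ and $L_1\preceq cL$.
\end{definition}

For example, $L_1$ is $1$-small. By the choice of $L_0$, every $c$-small divisor satisfies $\varepsilon(L)\le 2n+2$.

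\begin{lemma}\label{lemma:H}
For a $c$-small divisor $L$ there is an effective divisor $H$, linearly equivalent to a $G$-invariant one, with the following properties, where $R_m=H^0(mH)$.
\begin{enumerate}
\item One has $L\preceq H\preceq CL$ and $0<\varepsilon(H)\le C$, where $C$ depends only on $n$ and $c$.
\item One has $t_i\in R_1$ and $H^0(H\pm K_X)\neq 0$. The $t_i$ are \'etale coordinates on the smooth locus $X^\circ$ of $X\setminus\operatorname{Supp}H$.
\item One has $\partial^\alpha R_m\subset R_{m+|\alpha|}$.
\item The space $V=R_{2n+2}$ generates the field $\KKK$.
\end{enumerate}
\end{lemma}

\begin{proof}
The divisor $H_2=\dv(dt_1\wedge\ldots\wedge dt_n)+(n+1)H_1$ is effective, being the zero divisor of the determinant of the $1$-jets of $1,t_1,\ldots,t_n\in H^0(H_1)$. Since $2cL\succeq L_0$, Lemma~\ref{lemma:adjoint}(3) gives an effective divisor $H_3\sim K_X+2cL$. Put
$$
H=(2n+2)(H_1+H_2+H_3).
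$$
Then (2) is clear, and (1) follows from~\eqref{eq:L1}.

To prove (3), consider a prime divisor $P$ with local ring $\cO_P$. If $P$ is not a component of $H$, then $\partial^\alpha$ preserves $\cO_P$. Otherwise, choose \'etale coordinates $y_1,\ldots,y_n$ at the generic point of $P$ such that $\pi=y_1$ is a uniformizer. The Taylor homomorphism $\theta\colon\KKK\to\KKK[[\zeta_1,\ldots,\zeta_n]]$ with $\theta(y_i)=y_i+\pi\zeta_i$ sends $h$ into $\pi^{\ord_Ph}\cO_P[[\zeta]]$. With $u_i=\theta(t_i)-t_i$ we have $\theta(h)=\sum\partial^\alpha h\cdot u^\alpha$. Put $a=\mult_PH_1$. The series $\pi^au_i$ have coefficients in $\cO_P$, and the determinant $\delta$ of their linear parts satisfies
$$
\ord_P\delta=n+\mult_PH_2-a\le\tfrac12\mult_PH.
$$
Substituting $\zeta=\delta\zeta'$ and applying the formal inverse function theorem, we get $\zeta_i\in\cO_P[[\delta^{-2}u]]$. Hence $\ord_P\partial^\alpha h\ge\ord_Ph-|\alpha|\mult_PH$, as required.

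Since $H$ is big, the spaces $R_m$ together generate $\KKK$. Take $h\in R_m$ and a power $Q\ge m$ of $p$. Write $h=\sum h_\alpha^Qt^\alpha$, where $0\le\alpha_i<Q$. Then
$$
h_\alpha^Q=\partial^{(Q-1)\mathbf{1}}\big(h\,t^{(Q-1)\mathbf{1}-\alpha}\big)\in R_{(2n+1)Q}.
$$
So $h_\alpha\in R_{2n+1}$, which proves~(4).
\end{proof}

\begin{remark}\label{remark:powers}
Let $\fa$ be an ideal in an $\Om$-algebra $\cO$. Suppose that a subspace $W_1\subset\cO$ contains $1$ and a set of generators of $\fa$, and that a subspace $W_0$ surjects onto $\cO/\fa$. Then $W_0W_1^b$ surjects onto $\cO/\fa^b$ for every~$b$.
\end{remark}

\section{Fibrations}\label{section:fibrations}

In this section we show that a small divisor gives rise to a fibration with reduced fibers of bounded degree. It is convenient to express uniformity in terms of sequences. Fix $n$ and $c$, and consider an infinite sequence of data
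$$
(\kk,X,G,L_0,t_1,\ldots,t_n,x,L,H)
$$
as in Section~\ref{section:jets}, where $L$ is $c$-small. The field $\kk$ and its characteristic may vary. We omit the index of the term. A quantity is \emph{fixed} if it does not depend on this index, and \emph{bounded} if it has a fixed upper bound. The letter $C$ stands for various fixed positive integers. \emph{An assertion involving fixed parameters is understood to hold for all but finitely many terms.}

Put
$$
a_i=\sup\{\nu(s)_i/m\mid m\ge 1,\ 0\neq s\in (R_m)_{\Om}\}\ge 1.
$$
Pass to a subsequence and rename the coordinates, keeping the order on monomials, so that $a_1,\ldots,a_r$ tend to infinity and $a_{r+1},\ldots,a_n$ are bounded. Set $d=n-r$ and $\xi''=(\xi_{r+1},\ldots,\xi_n)$. Let $\mathbf{e}_i$ be the standard basis of $\ZZ^n$.

\begin{lemma}\label{lemma:sections}
For every fixed $j\ge 1$ there are $s_1,\ldots,s_r\in V_{\Om}$ with $\nu(s_i)=j\mathbf{e}_i$. Any such functions define at $x$ a complete intersection of dimension $d$ and multiplicity at most $j^r$.
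\end{lemma}

\begin{proof}
We start with a standard argument on orders of linear systems, cf.~\cite{SV}. An exponent $\beta$ is not a value of $\nu$ on $(R_m)_{\Om}$ if and only if a relation $\partial^\beta=\sum_{\gamma<\beta}c_\gamma\partial^\gamma$ with $c_\gamma\in\KKK$ holds on $R_m$. If the supports of $\beta$ and $\beta'$ are disjoint, then applying $\partial^{\beta'}$ to such a relation gives a relation of the same kind for $\beta+\beta'$. Thus if $\alpha$ is a value, then so is $\alpha_i\mathbf{e}_i$.

Let $i\le r$. Since $a_i>j$, there is $u\in(R_m)_{\Om}$, for some $m$, with $\nu(u)=b\mathbf{e}_i$ and $b>jm$. For a power $Q>b$ of $p$, write $Qj=lb+b'$ with $0\le b'<b$. Then $lm\le Q$. Multiplying $u^l\xi_i^{b'}\xi^{(Q-1)\mathbf{1}}$ by a non-zero element of $H^0(H+K_X)$, we get a section of $K_X+Q(n+2)H$ with value $Qj\mathbf{e}_i+(Q-1)\mathbf{1}$. Lemma~\ref{lemma:adjoint}(2) yields a section of $K_X+(n+2)H$ with value $j\mathbf{e}_i$. Its product with a non-zero element of $H^0(H-K_X)$ lies in $(R_{n+3})_{\Om}\subset V_{\Om}$.

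The second assertion holds because the ideal $(s_1,\ldots,s_r)+\fm_x^{m+1}$ has colength at most $j^r\binom{m+d}{d}$ for all $m$.
\end{proof}

For a generic point $z$ and a positive integer $\tau$, let $B_\tau(z)\subset X^\circ_{\Om}$ be the set of common zeros of all $s\in(R_m)_{\Om}$, $m\ge 1$, such that $\ord_zs>\tau m$. This closed set contains $z$ and increases with $\tau$. By Lemma~\ref{lemma:H}(3), applied to the derivatives of $s$ of order at most $l$, for $s\in(R_m)_{\Om}$ we have
\begin{equation}\label{eq:differentiate}
\ord_xs>\tau m+(\tau+1)l\quad\Longrightarrow\quad \ord_zs>l\ \text{ for all } z\in B_\tau(x).
\end{equation}
From now on, $\tau$ denotes any fixed integer greater than $n!\prod_{i>r}a_i$.

\begin{lemma}\label{lemma:base-locus}
One has $d\ge 1$ and $\dim_xB_\tau(x)=d$.
\end{lemma}

\begin{proof}
If $d=0$, the functions from Lemma~\ref{lemma:sections} generate an ideal of finite colength contained in $\fm_x^j$. By Remark~\ref{remark:powers}, we get $\varepsilon(H)\ge j/(2n+2)$ for every fixed $j$, contrary to Lemma~\ref{lemma:H}(1).

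Lemma~\ref{lemma:sections} with $j>(2n+2)\tau$ gives $\dim_xB_\tau(x)\le d$. Suppose that the inequality is strict. Then, for some $m$, several elements of $(R_m)_{\Om}$ of order greater than $\tau m$, together with the $m$-th powers of $d-1$ general linear forms in $\xi$, generate an ideal $\fa\subset\cO_x$ of finite colength. Give these forms weight~$\tau$, and complete them to a coordinate system by $r+1$ linear forms of weight $1$. The ideal of functions of weighted order at least $\tau mb$ contains $\fa^b+\fm_x^{\tau mb}$. As $b\to\infty$, its colength is asymptotic to $\tau^{r+1}(mb)^n/n!$.

By Remark~\ref{remark:powers}, there is $b_0$ such that this colength does not exceed the dimension of the image of $(R_{mb+b_0})_{\Om}$ in $\cO_x/\fm_x^{\tau mb}$. Counting the values of $\nu$, we bound the latter by
$$
(\tau mb)^r\prod_{i>r}\big(a_i(mb+b_0)+1\big).
$$
Thus $\tau\le n!\prod_{i>r}a_i$, a contradiction.
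\end{proof}

\begin{proposition}\label{proposition:fibration}
The set $B_\tau(x)$ has a unique irreducible component through~$x$. Its closure $Z$ is smooth at $x$ and does not depend on $\tau$. There is a $G$-invariant subfield $\EEE=\kk(Y)$, algebraically closed in $\KKK$, such that $Z$ is the reduced fiber through $x$ of the map $f\colon X\dashrightarrow Y$. The variety $Z$ is defined over a finite purely inseparable extension of $\EEE_x$.
\end{proposition}

\begin{proof}
Let $Z$ be a $d$-dimensional component of $B_\tau(x)$ through $x$, and put $\tau'=\tau^2+2\tau$. By Lemma~\ref{lemma:base-locus}, it is also a component of $B_{\tau'}(x)$. Let $z$ be a generic point of $Z$ over the algebraic closure of $\KKK_x$. It is a generic point of $X$, and $B_{\tau'}(x)$ coincides with $Z$ near $z$. By~\eqref{eq:differentiate} with $l=\tau m$, we have $B_\tau(z)\subset B_{\tau'}(x)$. As $\dim_zB_\tau(z)=d$, the set $B_\tau(z)$ coincides with $Z$ near $z$, and in particular is smooth at $z$. All generic points are conjugate, so every generic point $x'$ lies on a unique component $Z_{x'}$ of $B_\tau(x')$, and is smooth on it. Moreover, $Z_z=Z_x$. Independence of $\tau$ follows by comparing dimensions. Passing to closures, we have $g(Z_x)=Z_{g(x)}$ for $g\in G$, because the class of $H$ is $G$-invariant.

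Let $\EEE\subset\KKK$ consist of the functions that are constant on $Z$. This field is algebraically closed in $\KKK$ and does not depend on $x$, so it is $G$-invariant. The field of definition of $Z$ is finitely generated over $\kk$; let $\lambda$ be an element of it. Since $\Aut(\Om/\KKK_x)$ preserves $Z$, we have $\lambda^{p^l}=h(x)$ for some $l$ and $h\in\KKK$. An automorphism of $\Om$ taking $x$ to $z$ also preserves $Z$. Hence $h(z)=h(x)$, that is, $h\in\EEE$. This proves the last assertion. It follows that $Z$ contains the locus of $x$ over the algebraic closure of $\EEE_x$, which is the reduced fiber of $f$. The opposite inclusion holds by the definition of~$\EEE$.
\end{proof}

Fix $\tau$ and $j>(2n+2)\tau$, and let $s_1,\ldots,s_r$ be as in Lemma~\ref{lemma:sections}. These functions vanish on $Z$, and their initial forms have no common non-trivial zero with $\xi''=0$. Therefore $\xi''$ is a system of local coordinates on $Z$ at~$x$. We call the $d$ irreducible curves in $Z$ that coincide near $x$ with the coordinate axes the \emph{coordinate curves}.

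For a curve $\cC$ through $x$ and a non-zero finite-dimensional subspace $W\subset\KKK$, let $\deg_\cC W$ be the degree of the line bundle generated by $W$ on the smooth projective model of $\cC$. For a $\QQ$-divisor $D\succeq 0$, put
$$
\|D\|_\cC=\sup_m\frac{\deg_\cC H^0(mD)}{m}.
$$
This function is homogeneous and monotone with respect to $\preceq$.

\begin{lemma}\label{lemma:bounded}
There is a fixed constant $C$ such that
\begin{enumerate}
\item $\dim (R_m)_{\Om}|_Z\le Cm^d$ for all $m\ge 1$;
\item every non-zero element of $V_{\Om}|_Z$ has order at most $C$ at $x$;
\item $\|H\|_\cC\le C$ for every coordinate curve $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\cO,\fp)$ be the local ring of $X_{\Om}$ along $Z$. The ideal $\fa=(s_1,\ldots,s_r)$ of $\cO$ is generated by a regular sequence, and has colength at most $e=j^r$ by Lemma~\ref{lemma:sections}. So $\fp^e\subset\fa$. Let $h_1,\ldots,h_N\in R_m$ be linearly independent on~$Z$. The products $h_\mu s^\gamma$ with $|\gamma|<m$ lie in $(R_{(2n+3)m})_{\Om}$. They are linearly independent modulo $\fa^m$, hence modulo $\fp^{em}$. By~\eqref{eq:differentiate} with $l=em$, their non-trivial linear combinations have order at most $Cm$ at $x$. Thus
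$$
N\binom{m-1+r}{r}\le\binom{Cm+n}{n},
$$
and (1) follows.

If $u\in V_{\Om}|_Z$ has order $w$, then the products $u^a(\xi'')^\gamma$ with $a<w$ and $|\gamma|<w$ are linearly independent. There are at least $w^{d+1}/d!$ of them, and they lie in $(R_{(2n+3)w})_{\Om}|_Z$. So (1) implies~(2).

Finally, take elements of $R_m$ that are linearly independent on $\cC$, and multiply them by all monomials of degree at most $m$ in the $d-1$ coordinates vanishing on $\cC$. The products are linearly independent on $Z$, so $\dim(R_m)_{\Om}|_\cC\le Cm$ by~(1). For $m\ge 2n+2$ the space $R_m$ maps $\cC$ birationally onto its image. Considering the Hilbert function of the image, we obtain $\deg_\cC R_m\le Cm$.
\end{proof}

\section{Inseparable fibrations}\label{section:inseparable}

In this section we keep the notation of Section~\ref{section:fibrations}, and assume that the extension $\KKK/\EEE$ is inseparable for all terms of the sequence. In particular, $r\ge 1$. Our aim is to find another sequence of small divisors with a smaller value of~$d$. Put $y=f(x)$, and let $(\cO_y,\fm_y)$ be the local ring of $Y_{\Om}$ at $y$.

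An element of the perfect closure $\KKK^{\mathrm{perf}}$ has a polar $\QQ$-divisor on $X$. We say that this element, or its value at $x$, has \emph{bounded height} if its polar divisor is $\preceq CH$. The property is preserved by a bounded number of field operations. By Lemma~\ref{lemma:H}(3), it holds for derivatives of bounded order of elements of~$V$. We call a power series \emph{moderate} if its coefficients in every fixed degree have bounded height.

\begin{lemma}\label{lemma:moderate}
Write the formal germ of $Z$ at $x$ as $\xi_i=\phi_i(\xi'')$, $1\le i\le r$. Then the series $\phi_i$ are moderate, and $Z$ is defined over $\EEE_x^{1/Q}$ for a bounded power $Q$ of $p$.
\end{lemma}

\begin{proof}
The $j$-jets of $V_{\Om}$ are spanned by those of a bounded number of elements of $V$. To find a combination of these elements equal to $\xi_i^j$ plus larger monomials, one solves a consistent linear system of bounded size with entries of bounded height. So we may assume that the $s_i$ have this form and are moderate series over $\KKK_x$.

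Repeatedly replacing $\xi_i^j$ by $\xi_i^j-s_i$, we see that the $e=j^r$ monomials in $\xi_1,\ldots,\xi_r$ with all exponents less than $j$ generate $\KKK_x[[\xi]]/(s_1,\ldots,s_r)$ as a module over $\KKK_x[[\xi'']]$. Up to any fixed degree this process takes a bounded number of steps. Thus multiplication by $\xi_i$ is expressed by a matrix of moderate series. Its characteristic polynomial $\Phi(T)\in\KKK_x[[\xi'']][T]$ is monic of degree $e$, has moderate coefficients, and satisfies $\Phi(\phi_i)=0$.

By Proposition~\ref{proposition:fibration}, the series $\phi_i$ is purely inseparable over the fraction field of $\KKK_x[[\xi'']]$, and we have just shown that its degree is at most $e$. Since $\KKK_x[[\xi'']]$ is normal, it contains all $\phi_i^Q$ for some power $Q\le e$ of $p$. So $Z$ is defined over $\KKK_x^{1/Q}\cap\EEE_x^{\mathrm{perf}}=\EEE_x^{1/Q}$.

Fix $b\ge 1$. Let $\phi$ be the sum of the terms of $\phi_i$ of degree less than $b$, and let $\psi$ be the sum of those of degree $b$. Assume by induction that the coefficients of $\phi$ have bounded height. Give $T$ weight $b$ and the variables $\xi''$ weight $1$. The part of lowest weight of $\Phi(T+\phi)$ is a non-zero polynomial of weight at most $eb$ with coefficients of bounded height, and it is divisible by $T-\psi$. By Gauss's lemma, applied at every prime divisor of $X$, the coefficients of $\psi$ have bounded height.
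\end{proof}

The next lemma says that $H$ dominates the pull-back of a very positive linear system on the base.

\begin{lemma}\label{lemma:base}
For every fixed rational $\delta>0$ there are an integer $k\ge 1$, a divisor $\Delta\preceq\delta kH$, and a subspace $W\subset\EEE\cap H^0(\Delta)$ that separates $k$-jets on~$Y$. (The integer $k$ need not be bounded.)
\end{lemma}

\begin{proof}
Choose $v_1,\ldots,v_N\in V$ restricting to a basis of $V_{\Om}|_Z$. For $h\in V$, write $h|_Z=\sum\lambda_\mu(h)v_\mu|_Z$. Since $Z$ is defined over $\EEE_x^{1/Q}$, the constant $\lambda_\mu(h)^Q$ is the value at $x$ of a function $b_\mu(h)\in\EEE$. Evaluating at $x$, we obtain the identity $h^Q=\sum b_\mu(h)v_\mu^Q$ in $\KKK$.

By Lemma~\ref{lemma:bounded}, the number $N$ is bounded, and the $\lambda_\mu(h)$ are determined by jets of bounded order on $Z$. Cramer's rule and Lemma~\ref{lemma:moderate} give
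$$
\lambda_\mu(h)=\sum_{|\alpha|\le C}c_{\mu\alpha}\,\partial^\alpha h(x),
$$
where the $c_{\mu\alpha}$ have bounded height and do not depend on $h$. Hence the space $W_1\subset\EEE$ spanned by $1$ and all $b_\mu(h)$ lies in $H^0(\Delta_1)$ for some $\Delta_1\preceq CH$.

Fix an integer $l\ge 1$. By Lemma~\ref{lemma:sections} and~\eqref{eq:differentiate}, there are $u_1,\ldots,u_r\in V_{\Om}$ that have order at least $l$ at the points of $Z\cap X^\circ_{\Om}$, and whose common zero locus has dimension $d$ at $x$. Write
$$
u_i^Q=\sum b_{i\mu}v_\mu^Q,\qquad b_{i\mu}\in(W_1)_{\Om}.
$$
We claim that $b_{i\mu}\in\fm_y^l$. Let $X'$ be a model of the field $\KKK^Q\EEE$. The map $X'\dashrightarrow Y$ is separable, because the reduced fiber $Z$ is defined over $\EEE_x^{1/Q}$. Take a sufficiently generic point $z\in Z$, with image $z'$ in $X'$. Then $u_i^Q\in\fm_{z'}^l$. On the other hand, $X'$ is smooth over $Y$ at $z'$, and the $v_\mu^Q$ are linearly independent on~$Z$. Therefore the order of $\sum_\mu b_{i\mu}v_\mu^Q$ at $z'$ equals $\min_\mu\ord_yb_{i\mu}$. This proves the claim.

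The ideal of $\cO_y$ generated by all $b_{i\mu}$ has finite colength: otherwise, since $f$ is flat at $x$, the zero locus of the $u_i$ would have dimension greater than $d$. By Remark~\ref{remark:powers}, there is a finite-dimensional space $W_0\subset\EEE$ such that $W=W_0W_1^b$ separates $(bl-1)$-jets on $Y$ for all $b$. As $H$ is big, for large $b$ we have $W\subset H^0(\Delta)$ with $\Delta\preceq(C+1)bH$. Here $C$ does not depend on $l$, so it remains to take $l$ large.
\end{proof}

We now describe the restriction of $\ord_x$ to $\cO_y$. The argument with initial forms is essentially due to Hironaka~\cite{Hironaka}.

\begin{lemma}\label{lemma:weights}
There are powers $w_1\le\ldots\le w_r$ of $p$, and local coordinates $\eta_1,\ldots,\eta_r\in\EEE\otimes_\kk\KKK_x^{\mathrm{perf}}$ at $y$, whose initial forms at $x$ are $\omega_1^{w_1},\ldots,\omega_r^{w_r}$, where the linear forms $\omega_i$ are a basis of the conormal space of $Z$ at $x$. In particular, $\ord_x$ restricts on $\cO_y$ to the weighted order in which $\eta_i$ has weight~$w_i$.
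\end{lemma}

\begin{proof}
Consider the graded algebra spanned by the initial forms at $x$ of the elements of $\EEE\otimes\KKK_x$. The Hasse derivatives acting on the second factor preserve $\EEE\otimes\KKK_x$, and induce on initial forms, up to sign, the Hasse derivatives with respect to $\xi$. So this algebra, and its extension of scalars $\cB\subset\KKK_x^{\mathrm{perf}}[\xi]$, are stable under all Hasse derivatives in $\xi$.

We construct generators of $\cB$ by induction on the degree. Suppose that $\cB$ contains the subalgebra $\cB'$ generated by $\omega_1^{w_1},\ldots,\omega_l^{w_l}$ and coincides with it in degrees less than $w$, where the $\omega_i$ are independent linear forms and the $w_i\le w$ are powers of $p$. Let $P\in\cB\setminus\cB'$ be a form of degree $w$. Complete the $\omega_i$ to a system of variables, and delete from $P$ all monomials lying in $\cB'$. Unless a monomial $\omega^\alpha$ of $P$ is a variable raised to a power of $p$, it factors non-trivially as $\omega^\beta\omega^\gamma$ with $\binom{\alpha}{\beta}\neq 0$ in $\FFF_p$. Both factors then occur in derivatives of $P$, and hence lie in $\cB'$, which is impossible. Thus $w$ is a power of $p$, and $P=\omega_{l+1}^w$ for a new independent linear form $\omega_{l+1}$.

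Lift the resulting generators of $\cB$ to elements $\eta_i$. Since $f$ is flat at $x$, the map of completions $\hat{\cO}_y\to\hat{\cO}_x$ is injective, and by Chevalley's lemma it is a topological embedding. So $\hat{\cO}_y$ is the ring of power series in the $\eta_i$, and their number is $r$. Finally, the $\eta_i$ vanish on $Z$, so the $\omega_i$ vanish on $T_xZ$.
\end{proof}

\begin{lemma}\label{lemma:Gauss}
There is a coordinate curve $\cC$ along which the kernel of the map $\fm_y/\fm_y^2\to\fm_z/\fm_z^2$ varies with the generic point $z\in\cC$.
\end{lemma}

\begin{proof}
The map $\Omega^1_{\EEE/\kk}\otimes_\EEE\KKK\to\Omega^1_{\KKK/\kk}$ has rank $a<r$. Suppose that its kernel is defined over $\EEE$. Then there are $u_1,\ldots,u_a\in\EEE$, forming a part of a $p$-basis of $\KKK$, such that for every $h\in\EEE$ we have $dh\in\sum\EEE\,du_i$ in $\Omega^1_{\KKK/\kk}$. The derivations $\partial/\partial u_i$ preserve $\EEE$, commute, and have zero $p$-th powers. Their common kernel in $\EEE$ is $\EEE\cap\KKK^p=\EEE^p$. This gives $p^r=[\EEE:\EEE^p]\le p^a$, which is false.

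So some ratio $h\in\KKK$ of Pl\"ucker coordinates of the kernel is transcendental over~$\EEE$. As $t_{r+1},\ldots,t_n$ is a transcendence basis of $\KKK/\EEE$, the function $h$ stays transcendental after adjoining to $\EEE$ some $d-1$ of these elements. It is non-constant on the corresponding coordinate curve.
\end{proof}

\begin{lemma}\label{lemma:Wronskian}
There is a $G$-invariant divisor $D$ with $\deg D<0$ such that for every fixed rational $\delta>0$ one has $D+\delta H\succeq 0$ and $\|D+\delta H\|_\cC\ge\frac13$, where $\cC$ is the curve from Lemma~\ref{lemma:Gauss}.
\end{lemma}

\begin{proof}
Regard the $\omega_i$ as rational $1$-forms on $X$ with coefficients in $\KKK^{\mathrm{perf}}$. The order of a form along a prime divisor is the least order of its coefficients in a local frame. Define $\QQ$-divisors $\Theta_i$ by
$$
\Theta_1+\ldots+\Theta_i=\dv(\omega_1\wedge\ldots\wedge\omega_i).
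$$
By Lemma~\ref{lemma:moderate}, the span of all $\omega_i$ is defined over $\KKK^{1/Q}$. So it determines a $G$-invariant saturated subsheaf of the pull-back of $\Omega^1_X$ under the $Q$-th power Frobenius morphism of the smooth locus. Let $D$ be a $G$-invariant divisor representing its first Chern class. Then $\deg D<0$ and $D\sim_\QQ Q\sum\Theta_i$.

Take $W$, $k$, and $\Delta$ from Lemma~\ref{lemma:base}, applied so that $(r+1)Q\Delta\preceq\frac12\delta kH$; this is possible since $Q$ is bounded. For the rest of the proof we work with a single term of the sequence. Replacing $(W,k,\Delta)$ by $(W^b,bk,b\Delta)$, we may let $k$ tend to infinity. Put
$$
S=\Big\{\alpha\in\ZZ_{\ge 0}^r\ \Big|\ \sum w_i\alpha_i\le k\Big\},\qquad N=|S|,\qquad c_i=\sum_{\alpha\in S}\alpha_i.
$$
Computing the barycenter of a simplex, we get
\begin{equation}\label{eq:barycenter}
w_ic_i=\frac{kN}{r+1}\big(1+o(1)\big).
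\end{equation}

The image of $W_{\Om}$ in $\cO_x/\fm_x^{k+1}$ has basis $\eta^\alpha$, $\alpha\in S$. For an $N$-tuple $\mathbf{h}$ of elements of $W$, let $\operatorname{Wr}(\mathbf{h})\in\KKK^{\mathrm{perf}}$ be the element whose value at $x$ is the determinant of their jets in this basis. We claim that if it is non-zero, then
\begin{equation}\label{eq:Wronskian}
\dv\operatorname{Wr}(\mathbf{h})+N\Delta+\sum w_ic_i\Theta_i\ge 0.
\end{equation}
Indeed, let $P$ be a prime divisor, and let $g$ be a local equation of $\Delta$ along $P$. The $k$-jets of the functions in $g\mathbf{h}$ are regular along $P$. The bundle of jets is filtered by subbundles with quotients $\operatorname{Sym}^l\Omega^1_X$. So the leading term of the wedge product of these jets, namely
$$
g^N\operatorname{Wr}(\mathbf{h})\bigwedge_{\alpha\in S}\ \prod_i\omega_i^{w_i\alpha_i},
$$
is regular along $P$. Over the valuation ring of $P$ in $\KKK^{\mathrm{perf}}$, choose a part $\omega'_1,\ldots,\omega'_r$ of a frame of $\Omega^1_X$ such that $\omega_i$ equals $\lambda_i\omega'_i$ plus a combination of the $\omega'_l$ with $l<i$. Then $\ord_P\lambda_i=\mult_P\Theta_i$. Since the $w_i$ are non-decreasing powers of $p$, the monomials in the $\omega_i^{w_i}$ are expressed through those in the $(\omega'_i)^{w_i}$ by a triangular matrix. Its determinant is $\prod\lambda_i^{w_ic_i}$. This proves~\eqref{eq:Wronskian}.

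Divide all the Wronskians by a non-zero one. The ratios lie in $\KKK$; let $\Pi\subset\KKK$ be their span. By~\eqref{eq:Wronskian}, we have $\Pi\subset H^0(\Delta')$ for an effective $\QQ$-divisor $\Delta'\sim_\QQ N\Delta+\sum w_ic_i\Theta_i$. Since $H$ is big,~\eqref{eq:barycenter} shows that for large $k$
\begin{equation}\label{eq:upper}
\frac{(r+1)Q}{kN}\,\Delta'\preceq D+\delta H.
\end{equation}

It remains to bound $\deg_\cC\Pi$ from below. Replace $\cC$ by its smooth projective model. Let $\cJ$ be the quotient bundle of $(\cO_y/\fm_y^{k+1})\otimes\cO_\cC$ whose fiber at a generic point $z\in\cC$ is the image of $\cO_y$ in $\cO_z/\fm_z^{k+1}$. The bundle $\cJ$ is generated by $W$, and $\Pi$ is the corresponding system of Pl\"ucker coordinates. So $\deg_\cC\Pi=\deg\cJ$.

The function $\ord_z$ induces a decreasing filtration of the trivial bundle $(\fm_y/\fm_y^2)\otimes\cO_\cC$ by subbundles. Let $\cM_w$ be its graded piece of weight $w$, and put $\sigma_w=\sum_{w'\le w}\deg\cM_{w'}$. Each $\sigma_w$ is the degree of a quotient of a trivial bundle, so $\sigma_w\ge 0$. Moreover, $\sigma_w=0$ for large $w$, and $\sigma_1\ge 1$ by Lemma~\ref{lemma:Gauss}. Hence
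$$
\sum_w\frac{\deg\cM_w}{w}=\sum_w\sigma_w\Big(\frac1w-\frac1{w+1}\Big)\ge\frac12.
$$
Filter $\cJ$ by the images of the powers of $\fm_y$. By Lemma~\ref{lemma:weights}, applied at $z$, the associated graded sheaf modulo torsion is the quotient of $\operatorname{Sym}(\fm_y/\fm_y^2)\otimes\cO_\cC$ by its part of weight greater than $k$. This quotient is filtered with graded pieces $\bigotimes_w\operatorname{Sym}^{l_w}\cM_w$, where $\sum wl_w\le k$. In its degree, $\deg\cM_{w_i}$ appears with the coefficient $c_i$. As torsion has non-negative degree,~\eqref{eq:barycenter} gives
$$
\deg\cJ\ge\frac{kN}{r+1}\Big(\frac12-o(1)\Big).
$$
Together with~\eqref{eq:upper}, this proves the lemma.
\end{proof}

\begin{proposition}\label{proposition:descent}
After passing to a subsequence, there are $2c$-small divisors $L'$ for which the construction of Section~\ref{section:fibrations} gives fibers of dimension $d'<d$.
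\end{proposition}

\begin{proof}
Recall that $H\preceq CL$. By Lemma~\ref{lemma:Wronskian}, we can choose integers $b$ tending to infinity so slowly that
$$
D+\tfrac1{2b}L\succeq 0,\qquad \big\|D+\tfrac1{2b}L\big\|_\cC\ge\tfrac13.
$$
Put $L'=L+bD$. Then $L'\succeq\frac12L$ and $\deg L'<\deg L$, so $L'$ is $2c$-small. Denote by primes the objects attached to $L'$, with the same coordinates $t_i$ and the same order on monomials. We have $\|H'\|_\cC\ge\|L'\|_\cC\ge b/3$.

Since $H\preceq CH'$, we have $a_i\le Ca'_i$ for all $i$, and $B'_\tau(x)\subset B_{C\tau}(x)$ near~$x$ for all $\tau$. Thus $d'\le d$ and $Z'\subset Z$. If $d'=d$, then $Z'=Z$, and $\cC$ is a coordinate curve for $H'$ as well. This contradicts Lemma~\ref{lemma:bounded}(3) for~$H'$.
\end{proof}

\section{Towers of fibrations}\label{section:towers}

In this section we obtain a substitute for the equivariant Minimal Model Program, and combine it with Section~\ref{section:groups} to prove the theorems stated in the introduction.

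\begin{proposition}\label{proposition:step}
For every $n$ there is a constant $b(n)$ with the following property. Let $\KKK\neq\kk$ be a separably rationally connected function field of transcendence degree at most $n$ over a perfect field $\kk$, and let $G\subset\Aut(\KKK/\kk)$ be a finite group. Then there is a $G$-invariant subfield $\kk\subset\EEE\subsetneq\KKK$ such that $\KKK/\EEE$ is regular, and a $G$-invariant finite-dimensional $\EEE$-subspace $M\subset\KKK$ that defines a birational model $F\subset\PP(M^\vee)$ of $\KKK/\EEE$ of degree at most $b(n)$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of triples $(\kk,\KKK,G)$, with constant transcendence degree, whose $l$-th term has no such model of degree at most $l$. For each term choose $X$ by Lemma~\ref{lemma:model}, and then $L_0$ and the $t_i$ as in Section~\ref{section:jets}. Consider all ways to pass to a subsequence, to fix $c$, and to choose $c$-small divisors $L$, together with $H$, so that the setting of Section~\ref{section:fibrations} applies. There is at least one, since $L_1$ is $1$-small. Take one with the least~$d$.

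By Proposition~\ref{proposition:descent}, the extension $\KKK/\EEE$ is separable, and hence regular, for infinitely many terms. We have $\EEE\neq\KKK$ by Lemma~\ref{lemma:base-locus}. Choose a $G$-invariant divisor linearly equivalent to a multiple of $H$ whose space of sections is $V$, and let $M$ be the $\EEE$-span of its sections. By Lemma~\ref{lemma:H}(4), the space $M$ defines a birational model $F$ of $\KKK/\EEE$. Its extension of scalars to $\Om$ is the image of $Z$ under the map given by $V$. So $\deg F$ is bounded by Lemma~\ref{lemma:bounded}(1), contrary to the choice of the sequence.
\end{proof}

From now on, $C$ denotes constants that depend only on $n$. In the situation of Proposition~\ref{proposition:step}, let $A$ be the stabilizer of $F_{\bar{\EEE}}$ in $\PGL(M\otimes_\EEE\bar{\EEE})$. It acts faithfully on $F_{\bar{\EEE}}$, and we regard it as a linear group through its action on $\operatorname{End}(M)\otimes\bar{\EEE}$. Since $F$ spans $\PP(M^\vee)$, we have $\dim M\le b(n)+n$. As a set, $F$ is cut out by equations of degree at most $b(n)$, and therefore so is the preimage of $A$ in $\GL(M\otimes\bar{\EEE})$. By B\'ezout's theorem, the total degree of $A$ is at most $C$. In particular, $[A:A^0]\le C$.

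\begin{lemma}\label{lemma:induction}
In this situation, assume that $\FFF_q$ is algebraically closed in $\kk$, and that the image of $G$ in $\Aut(\EEE)$ has a normal $p$-subgroup of derived length at most $l$ and index~$I$. Then $G$ has a normal $p$-subgroup of derived length at most $l+\dim F$ and index at most $CIq^{\rd(A)}$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the kernel of $G\to\Aut(\EEE)$, and let $G'\supset\Gamma$ be the preimage of the given $p$-subgroup. Then $\Gamma\subset A$, and $[\Gamma:\Op(\Gamma)]\le Cq^{\rd(A)}$ by Lemma~\ref{lemma:count}(1). The group $G$ acts semilinearly on $M$ and preserves $F$, so it normalizes $\Gamma^0=\Gamma\cap A^0$. Conjugation by $G$ also preserves the characteristic polynomials of the elements of $\Gamma$ on $\operatorname{End}(M)$, because their coefficients lie in $\FFF_q$. Lemma~\ref{lemma:extension} now gives $[G':\Op(G')]\le Cq^{\rd(A)}$.

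Let $P$ consist of the elements of $\Op(G')$ that act trivially on $\Gamma/\Gamma^0$ by conjugation. It is normal in $G$, and has index at most $C$ in $\Op(G')$. The image of $P\cap\Gamma$ in $A/A^0$ is abelian, so $\dl(P\cap\Gamma)\le\dim F$ by Corollary~\ref{corollary:length}. Hence $\dl(P)\le l+\dim F$.
\end{proof}

By Lemma~\ref{lemma:model}, the field $\EEE$ in Proposition~\ref{proposition:step} either equals $\kk$ or is again separably rationally connected. So if $\KKK$ has transcendence degree $n$, repeated application of the proposition gives a tower of $G$-invariant fields
\begin{equation}\label{eq:tower}
\kk=\EEE_0\subsetneq\EEE_1\subsetneq\ldots\subsetneq\EEE_s=\KKK.
\end{equation}
Let $F_i$ and $A_i$ be the variety and the group attached to $\EEE_i/\EEE_{i-1}$, and put $d_i=\dim F_i$. Then $\sum d_i=n$, and $\rd(A_i)\le d_i^2+2d_i$ by Lemma~\ref{lemma:dimension}. Note that
\begin{equation}\label{eq:sum}
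\sum(d_i^2+2d_i)\le(n-1)^2+1+2n=n^2+2\qquad\text{if } s\ge 2.
\end{equation}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:gap}}]
Consider the tower~\eqref{eq:tower} for $\KKK=\FFF_q(X)$. The image $G_1$ of $G$ in $\Aut(\EEE_1)$ lies in $A_1(\FFF_q)$. Let $U'\subset A_1$ be the subgroup given by Corollary~\ref{corollary:bottom}, and put $m=\dim A_1/U'\le d_1^2+2d_1$. A connected linear algebraic group of dimension $m$ has at most $(q+1)^m$ points over $\FFF_q$. Thus $G_1\cap U'$ is a normal $p$-subgroup of $G_1$ of derived length at most $d_1-1$ and index at most $Cq^m$.

Applying Lemma~\ref{lemma:induction} to the remaining steps, we find a normal $p$-subgroup of $G$ of derived length at most $n-1$ and index at most
$$
Cq^{m+\rd(A_2)+\ldots+\rd(A_s)}.
$$
By~\eqref{eq:sum} and Lemma~\ref{lemma:dimension}(2), the exponent is at most $n^2+2$, unless $s=1$ and $F_1$ becomes isomorphic to $\PP^n$ over $\bar{\FFF}_q$. In the latter case $F_1\cong\PP^n$, because the Brauer group of $\FFF_q$ is trivial. Since $F_1$ is then a birational model of $X$ on which $G$ acts regularly, the first alternative of the theorem holds.
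\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:fields}}]
We may replace $\kk$ by its perfect closure. Apply Lemma~\ref{lemma:induction} to all steps of the tower~\eqref{eq:tower} for $\KKK=\kk(\PP^n)$. We get a normal $p$-subgroup of $G$ of derived length at most $n$ and index at most $Cq^{\sum\rd(A_i)}$. If the exponent is at most $n^2+2$, we are done, because $Cq^{n^2+2}<|\PGL_{n+1}(\FFF_q)|$ as soon as $q^{2n-2}\ge 2C$. Otherwise $s=1$, and $F_1$ is a rational Severi--Brauer variety, so $F_1\cong\PP^n$ and $G$ embeds into $\PGL_{n+1}(\kk)$. Then $\Op(G)$ has the required properties by Corollary~\ref{corollary:length} and Lemma~\ref{lemma:count}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:main}}]
Apply Theorem~\ref{theorem:gap} to $\PP^n$, taking the trivial subgroup if $G$ is conjugate into $\PGL_{n+1}(\FFF_q)$. For every $q$ this gives a normal $p$-subgroup of derived length at most $n-1$ and index at most
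$$
\max\big\{|\PGL_{n+1}(\FFF_q)|,\ C(n)q^{n^2+2}\big\}.
$$
Choose $q_0(n)$ so that $q_0(n)^{2n-2}\ge 2C(n)$, and let $J(n)$ bound this maximum for all $q<q_0(n)$. If $q\ge q_0(n)$, the second entry is strictly smaller than the first. So the index is smaller than $|\PGL_{n+1}(\FFF_q)|$ unless $G$ is conjugate to the whole group $\Aut(\PP^n)$. For that group the bound is attained by Example~\ref{example:Pn}.
\end{proof}

\end{document}
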